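\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\title{Non-divisible cycles deep in the Bloch--Beilinson filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\R{\mathbf{R}}
\def\C{\mathbf{C}}
\def\P{\mathbf{P}}
\def\BB{\mathbf{B}}
\def\A{\mathcal{A}}
\def\OO{\mathcal{O}}
\def\fA{\mathfrak{A}}
\def\fS{\mathfrak{S}}
\def\fT{\mathfrak{T}}
\def\fW{\mathfrak{W}}
\def\fY{\mathfrak{Y}}
\def\KK{\overline{K}}
\def\arrow{\rightarrow}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\maketitle

Bloch and Esnault discovered that a homologically trivial cycle on a smooth
complex projective variety need not be divisible in the Chow group \cite{BE}.
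Using their method, Schoen showed that a Chow group modulo a prime number $l$
can be infinite \cite{Schoen}. Rosenschon and Srinivas proved this for a very
general principally polarized abelian 3-fold and almost all $l$, and Totaro
proved it for all $l$ \cite{RS, Totaro}. Diaz and Scavia gave further
examples \cite{Diaz, Scavia}.

These examples all come from cycles of codimension 2 which are detected by an
Abel--Jacobi map. Much less is known about the kernel of the Abel--Jacobi map.
For zero-cycles it is a $\Q$-vector space, by Roitman's theorem. Nori showed
that in general it can be nonzero modulo algebraic equivalence and torsion
\cite{Nori93}, and it can even have infinite rank modulo algebraic equivalence
\cite{AC, Fakhruddin}. Those arguments use rational coefficients and say
nothing about divisibility. Soul\'e--Voisin and Schreieder found non-divisible
cycles in the kernel, but their cycles are torsion \cite{SV, Schreieder}. As
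far as we know, it has remained open whether the kernel of the Abel--Jacobi map
is always divisible modulo torsion. Colliot-Th\'el\`ene and Schreieder recently
proved divisibility modulo torsion for several other motivic groups \cite{CTS}.

In this paper, we show that the answer is no, and that divisibility fails at
every depth of the Bloch--Beilinson filtration. For each $d\geq 1$, we
construct a smooth complex projective variety $X$ of dimension $d+2$ such that
$(\gr^d_F CH_1(X))/l$ is infinite for all prime numbers $l$
(Theorem \ref{main}). Here $F$ is the filtration of section \ref{filtration}.
It is defined without any conjectures, and its graded pieces are torsion-free.

The proof does not use the Bloch--Esnault method, which is tied to codimension
2 by the Merkurjev--Suslin theorem. Instead, we attach to a family of 1-cycles
a class in the top coherent cohomology of a negative line bundle on the base.
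Dividing the cycle by $l$ may require an arbitrary ramified covering of the
base. The point is that no such covering makes our cohomology class divisible
on a model in mixed characteristic $(0,l)$. That follows from Bhatt's derived
form of Andr\'e's direct summand theorem. To pass from one cycle to infinitely
many, we use Nori's method of isogenies \cite{Nori89}, as adapted to finite
coefficients in \cite{RS, Totaro}.

Products with projective spaces and generically finite coverings give examples
in other codimensions:

\begin{corollary}
\label{range}
Let $n\geq 3$. There is a smooth complex projective variety $X$ of dimension
$n$ such that $(\gr^{\nu}_F CH^r(X))/l$ is infinite whenever $1\leq \nu<r<n$
and $l$ is prime.
\end{corollary}

Cycles algebraically equivalent to zero form a divisible group. So we also get
a statement about the Griffiths group, which makes no reference to the
filtration.

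\begin{corollary}
\label{aj}
Let $n\geq 4$. There is a smooth complex projective variety $X$ of dimension
$n$ with the following property for all $3\leq r\leq n-1$. Let $G$ be the group
of homologically trivial codimension-$r$ cycles on $X$ with zero Abel--Jacobi
invariant, modulo algebraic equivalence and torsion. Then $G/l$ is infinite for
every prime number $l$.
\end{corollary}

The ranges in both corollaries are the largest that the standard expectations
allow. The group $\gr^0_F CH^r(X)$ is finitely generated. For $r=1$ or $r=n$,
every homologically trivial cycle has a nonzero multiple which is algebraically
trivial, and so $\gr_F^{\nu}CH^r(X)$ is divisible for all $\nu\geq 1$. Finally,
$F^rCH^r(X)$ is conjectured to be algebraically trivial modulo torsion
\cite{Jannsen00, Voisin}. That would make $\gr_F^{\nu}CH^r(X)$ divisible for
$\nu\geq r$. For $r=2$, Nori conjectured that the group $G$ is zero
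\cite{Nori93}.

\section{The filtration}
\label{filtration}

Consider smooth projective varieties over an algebraically closed field of
characteristic zero. We write $H^*(X)$ for $l$-adic cohomology with $\Q_l$
coefficients, or for rational singular cohomology if the field is $\C$. By the
comparison theorems, whether a correspondence acts as zero on $H^j(X)$ does not
depend on this choice.

We use the following version of Shuji Saito's filtration \cite{Saito}. Let
$F^0CH^*(X)_{\Q}=CH^*(X)_{\Q}$. Define $F^{\nu+1}CH^*(X)_{\Q}$ to be the span
of all classes $\Gamma_*x$, where $X'$ is a smooth projective variety, $x$ is
in $F^{\nu}CH^r(X')_{\Q}$ for some $r$, and $\Gamma$ is a correspondence from
$X'$ to $X$ (of any degree) that acts as zero on $H^{2r-\nu}(X')$. This is a
decreasing filtration, preserved by correspondences and by automorphisms of the
base field. If a filtration as conjectured by Bloch and Beilinson exists, then
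it is equal to $F$; see \cite[section 5]{Jannsen94}. We will not use that fact.

The subspace $F^1$ consists of the homologically trivial classes. Over $\C$,
every element of $F^2$ has a nonzero multiple with zero Abel--Jacobi invariant.
Indeed, an integral correspondence that acts as zero on $H^{2r-1}(X',\Q)$ acts
as zero on the corresponding intermediate Jacobian.

Let $F^{\nu}CH^r(X)$ be the inverse image of $F^{\nu}CH^r(X)_{\Q}$ in the
integral Chow group. The groups $CH^r(X)/F^{\nu+1}$ and
$\gr^{\nu}_FCH^r(X)=F^{\nu}/F^{\nu+1}$ are then torsion-free.

Now let $\KK$ be an algebraically closed field of transcendence degree $d$ over
$\C$. A {\it spread }of a cycle on a smooth projective $\KK$-variety $X$ is an
extension of it to a smooth projective model $\pi\colon\mathcal{X}\arrow U$ of
$X$. Here $U$ is a smooth affine complex variety of dimension $d$ with
$\C(U)\subset \KK$. Any two spreads of a Chow class agree after enlarging
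$\C(U)$ and shrinking $U$.

\begin{lemma}
\label{spread}
Every element of $F^{d+1}CH^r(X)$ has a spread whose class in
$H^{2r}(\mathcal{X},\Q)$ is zero.
\end{lemma}

\begin{proof}
Let $G^{\nu}CH^r(X)_{\Q}$ be the space of classes that have a spread whose
cohomology class is in the $\nu$th step of the Leray filtration for $\pi$. A
correspondence spreads out to a relative correspondence over some $U$. This
induces a map between the complexes $R\pi_*\Q$, up to a shift, and hence a map
of Leray spectral sequences. On $H^{\nu}(U,R^{2r-\nu}\pi_*\Q)$, that map is
induced by the action on the cohomology of the fibers. So a correspondence that
acts as zero on $H^{2r-\nu}$ sends $G^{\nu}CH^r$ into $G^{\nu+1}$. By
induction, $F^{\nu}\subset G^{\nu}$ for all $\nu$. Since $U$ is affine of
dimension $d$, a local system on $U$ has no cohomology in degrees greater than
$d$. Therefore step $d+1$ of the Leray filtration is zero.
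\end{proof}

\section{Ball quotients}
\label{ball}

Fix $d\geq 1$. We start with one of Shimura's families of abelian varieties
\cite{Shimura}. Let $E=\Q(i,\sqrt{2})$, and consider the hermitian form
$$h=-\sqrt{2}\,|z_0|^2+|z_1|^2+\cdots+|z_d|^2$$
on $E^{d+1}$. We have $E^{d+1}\otimes_{\Q}\R=\C^{d+1}\oplus\C^{d+1}$, where $h$
has signature $(d,1)$ on the first summand and is positive definite on the
second. Let $\BB\subset\P^d$ be the ball of negative lines in the first
summand. Let $SU(h)$ be the group of $E$-linear isometries of $h$ with
determinant 1. It is dense in $SU(d,1)$, by real approximation. Choose a
torsion-free congruence subgroup $\Gamma\subset SU(h)$ preserving the lattice
$\OO_E^{d+1}$. Since $h$ is anisotropic, $B=\Gamma\backslash\BB$ is compact. It
is a smooth projective $d$-fold with ample canonical bundle.

A point $x\in\BB$ gives a complex structure on $E^{d+1}\otimes_{\Q}\R$, equal
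to $-i$ on the line $x$ and to $i$ on both $x^{\perp}$ and the second summand.
The quotients by $\OO_E^{d+1}$ form an abelian scheme $\A_B\arrow B$ of
relative dimension $2d+2$, polarized by a multiple of the imaginary part of
$h$. Let $L$ be the line bundle on $B$ given by the tautological bundle on
$\BB$. Then $L^{d+1}\cong K_B$, and so $L$ is ample. By construction, $L$ is a
direct summand of the Hodge subbundle of $H_1(\A_B/B)\otimes\OO_B$. The
polarization identifies that subbundle with the bundle of invariant 1-forms. So
we have a section
$$\alpha\in H^0(\A_B,\Omega^1_{\A_B/B}\otimes L^{-1})$$
which is nonzero on every fiber. We use the same letters $L$ and $\alpha$ for
their pullbacks to other schemes.

For $\gamma\in SU(h)$, let
$B_{\gamma}=(\Gamma\cap\gamma^{-1}\Gamma\gamma)\backslash\BB$. The maps
$x\mapsto x$ and $x\mapsto\gamma x$ give two finite etale morphisms
$p,q\colon B_{\gamma}\arrow B$, the {\it Hecke correspondence }of $\gamma$. A
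suitable integer multiple of $\gamma$ defines an isogeny
$p^*\A_B\arrow q^*\A_B$ over $B_{\gamma}$.

Next, we use a Bloch--Gieseker covering \cite{BG} to make $L$ the pullback of
the anticanonical bundle of $\P^d$. Choose an even number $m$ such that $L^m$
is very ample. Let $t_0,\ldots,t_d$ be general sections of $L^m$. Their zero
divisors $D_0,\ldots,D_d$ are smooth, cross normally, and have no common point.
In the product of the total space of $L^{\oplus (d+1)}$ with $\P^d$, consider
the closed subscheme
$$y_i^m=t_i\quad (0\leq i\leq d),\qquad
[y_0:\cdots:y_d]=[x_0^{d+1}:\cdots:x_d^{d+1}].$$
Over $B-D_j$, it is given by the equations $y_j^m=t_j$ and
$(x_i/x_j)^{m(d+1)}=t_i/t_j$ for $i\neq j$. So it is smooth, and it is finite
and flat over $B$. Let $S$ be a connected component, with its projection
$f\colon S\arrow\P^d$. Sending $y_i$ to $x_i^{d+1}$ defines an isomorphism
$$L\cong f^*\OO(d+1)$$
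on $S$. In particular, $f$ is finite and surjective.

Let $\sigma$ be the involution over $B$ that sends $x_1$ to $-x_1$ and $y_1$ to
$(-1)^{d+1}y_1$, and fixes the other coordinates. It fixes the ample divisor
$D=\{x_1=0\}\subset S$ pointwise, and therefore maps $S$ to itself. As a set,
$D$ is the inverse image of $D_1$. The isomorphism $L\cong f^*\OO(d+1)$ is
$\sigma$-equivariant, where $\sigma$ acts on $L$ as on any pullback from $B$.
Let
$$e=\frac{1}{x_0\cdots x_d}\in H^d(\P^d_{\Z},\OO(-d-1))\cong\Z$$
be the standard generator. We also write $e$ for its pullback to any scheme
over $\P^d_{\Z}$. Then $\sigma^*e=-e$ in $H^d(S,L^{-1})$.

Let $\A=\A_B\times_B S$. Let $Y_B\subset\A_B$ be a general complete
intersection of very ample divisors with $\dim Y_B=d+1$, and let
$Y=Y_B\times_B S\subset\A$. By Bertini's theorem, $Y_B$ and $Y$ are smooth and
connected. The involution $\sigma$ acts on $\A$ and $Y$.

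Let $K=\C(B)$, with algebraic closure $\KK$. Let $C\subset A$ be the generic
fibers of $Y_B\subset \A_B$ over $B$. Thus $C$ is a smooth complete
intersection curve in the abelian variety $A$ over $K$. By the Lefschetz
theorem, $C$ is geometrically connected, the invariant 1-forms on $A$ restrict
injectively to $C$, and $J(C)\arrow A$ is surjective. Our variety is
$$X=C_{\KK}\times_{\KK} Y_{\KK},$$
where $Y_{\KK}=Y\times_{\C}\KK$. It has dimension $d+2$ and is defined over
$K$. Since $\KK$ is isomorphic to $\C$ as an abstract field, we can also view
$X$ as a complex variety.

Call a point $s\in S(\KK)$ {\it generic }if it lies over the generic point of
$S$. The fibers $Y_s\subset\A_s$ then have the properties just stated for
$C\subset A$. Write $\iota_s$ for the inclusion of $\A_s$ in $\A_{\KK}$, or of
$Y_s$ in $Y_{\KK}$. Suppose that $s$ is generic and that
$u\colon A_{\KK}\arrow\A_s^{\vee}$ is an isogeny. Let $P$ be the pullback of
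the Poincar\'e bundle to $A_{\KK}\times\A_s$, and let $\delta$ be a divisor on
$C_{\KK}\times Y_s$ representing the restriction of $P$. Define
$$z(s,u)=(1-\sigma_*)(1\times\iota_s)_*\delta\in CH_1(X)=CH^{d+1}(X),$$
with $\sigma$ acting on the second factor of $X$.

\begin{lemma}
\label{deep}
The class $z(s,u)$ is in $F^dCH_1(X)$.
\end{lemma}

\begin{proof}
Consider the class
$$\widetilde{z}=(1-\sigma_*)(1\times\iota_s)_*c_1(P)
\in CH^{d+1}(A_{\KK}\times\A_{\KK}).$$
Since $Y\arrow S$ is smooth over $s$, this restricts to $z(s,u)$ on $X$. So it
suffices to show that $\widetilde{z}$ is in $F^d$.

Choose a polynomial $Q$ over $\Q$ with $Q(2)=1$ and $Q(2^i)=0$ for all
$0\leq i\leq 4d+4$ with $i\neq 1$. Let $[2]_A$ and $[2]_{\A}$ denote
multiplication by 2 on $A$ and on the abelian scheme $\pi\colon\A\arrow S$.
Define a correspondence on $A_{\KK}\times\A_{\KK}$ by
$$\Pi=Q([2]_A^*)\circ Q([2]_{\A}^*)\circ\frac{1-\sigma^*}{2}.$$
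Both $[2]_A^*$ and $[2]_{\A}^*$ multiply $\widetilde{z}$ by 2, because the
Poincar\'e bundle is biadditive and flat pullback commutes with pushforward.
Also $\sigma^*\widetilde{z}=-\widetilde{z}$. So
$\Pi\widetilde{z}=\widetilde{z}$.

The operator $[2]_{\A}^*$ acts on $H^j(S,R^i\pi_*\Q)$ by $2^i$. So on
cohomology, $\Pi$ is a projection onto
$$\bigoplus_j H^1(A_{\KK})\otimes H^j(S,V)^-,$$
where $V=R^1\pi_*\Q$ and the minus sign denotes the $(-1)$-eigenspace of
$\sigma$. Since $S-D$ is smooth and affine, $H^j(S,V)$ injects into $H^j(D,V)$
for $j<d$. The involution $\sigma$ acts trivially on $H^j(D,V)$, because it
fixes $D$ pointwise and $V$ is pulled back from $B$. Therefore $H^j(S,V)^-=0$
for $j<d$. By Poincar\'e duality, the same holds for $j>d$.

Thus $\Pi$ acts as zero on cohomology in every degree other than $d+2$. In
particular, it acts as zero on $H^{2(d+1)-\nu}$ for $0\leq\nu<d$. For such
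$\nu$, if $\widetilde{z}$ is in $F^{\nu}$, then
$\widetilde{z}=\Pi\widetilde{z}$ is in $F^{\nu+1}$. So $\widetilde{z}$ is in
$F^d$.
\end{proof}

\section{Non-divisibility at every prime number}

\begin{lemma}
\label{nondiv}
Let $s\in S(\KK)$ be generic, let $u\colon A_{\KK}\arrow\A_s^{\vee}$ be an
isogeny, and let $l$ be a prime number. For $a$ sufficiently large, $z(s,u)$ is
not divisible by $l^a$ in $CH_1(X)/F^{d+1}$.
\end{lemma}

\begin{proof}
The main tool is Bhatt's derived version \cite[Theorem 1.2]{Bhatt} of the
direct summand theorem, which was conjectured by Hochster and proved by Andr\'e
\cite{Andre}.

\begin{theorem}
\label{dds}
Let $O$ be a regular noetherian ring, and let $Z\arrow\Spec O$ be a proper
surjective morphism. Then $O\arrow R\Gamma(Z,\OO_Z)$ splits in the derived
category of $O$-modules.
\end{theorem}

We need the following consequence. It is a form of the global $+$-regularity of
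projective space, in the sense of \cite{BMPSTWW}.

\begin{lemma}
\label{retract}
Let $R$ be a discrete valuation ring, and let $\fT\arrow\P^d_R$ be proper and
surjective. Write $L$ for the pullback of $\OO(d+1)$. Then there is an
$R$-linear map $\rho\colon H^d(\fT,L^{-1})\arrow R$ with $\rho(e)=1$.
\end{lemma}

\begin{proof}
Let $Z$ be the total space of the pullback of $\OO(-1)$ to $\fT$. The natural
morphism $b\colon Z\arrow\Spec R[x_0,\ldots,x_d]$ is proper and surjective. By
Theorem \ref{dds}, the map $\OO\arrow Rb_*\OO_Z$ splits. Restrict to the
complement of the zero section $x_0=\cdots=x_d=0$, and take $H^d$. We find that
the direct sum of the pullback maps
$$\bigoplus_{j\in\Z}H^d(\P^d_R,\OO(j))\arrow
\bigoplus_{j\in\Z}H^d(\fT,\OO(j))$$
is a split injection of $R$-modules. So the same is true for the summand
$j=-d-1$, whose source is $R\cdot e$.
\end{proof}

We begin the proof of Lemma \ref{nondiv} by moving our cycle to
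$\A_s\times Y_{\KK}$. The composition
$\lambda\colon A^{\vee}\arrow J(C)\arrow A$ is an isogeny: up to sign, it is
the pullback of the principal polarization of $J(C)$ by a homomorphism with
finite kernel. So there are an isogeny $v\colon A_{\KK}\arrow\A_s$ and a
positive integer $N$ such that $v\circ\lambda\circ u^{\vee}$ is multiplication
by $N$ on $\A_s$. Let $\delta'=(v|_C\times 1)_*\delta$. This is a 1-cycle on
$\A_s\times Y_s\subset\A_s\times Y_{\KK}$.

For a general point $t\in Y_s$, the zero-cycle $\delta'(t)$ on $\A_s$ has sum
$v\lambda u^{\vee}(t)=Nt$. Therefore every invariant 1-form $\beta$ on $\A_s$
satisfies
\begin{equation}
\label{trace}
\operatorname{Tr}_{\delta'/Y_s}(\beta)=N\beta|_{Y_s}.
\end{equation}
Here the left side is the sum, with multiplicities, of the traces of $\beta$
from those components of $\delta'$ that dominate $Y_s$. The pushforward of
$z(s,u)$ by $v|_C\times 1$ is
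$$z'=(1-\sigma_*)\delta'\in CH_1(\A_s\times Y_{\KK}).$$
Since pushforward preserves $F$, it suffices to bound the divisibility of $z'$
modulo $F^{d+1}$. For the rest of the proof, we use $s$ to view $\KK$ as an
algebraic closure of $\C(S)$.

Next, we define an invariant of 1-cycles on $\A_s\times Y_{\KK}$. It is a
Serre-dual relative of Mumford's pullback of holomorphic forms by families of
cycles \cite{Mumford}. We write $\int$ for the trace map of Serre duality on a
smooth projective variety. It agrees with ordinary integration up to a constant
that depends only on the dimension.

Let $S'$ be a smooth complex projective variety with a generically finite
surjective morphism $g\colon S'\arrow S$, and let $\A'=\A\times_S S'$. For
$\theta\in H^0(S',K_{S'}\otimes L)$, the product $\theta\wedge\alpha$ is a
holomorphic $(d+1)$-form on $\A'$. (Lift $\alpha$ locally to an absolute
1-form. The product does not depend on the lift, since $\theta$ has top degree
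on $S'$.)

In the case $S'=S$, the map
$$H^0(S,K_S\otimes L)\arrow H^0(Y,K_Y),\qquad
\theta\mapsto(\theta\wedge\alpha)|_Y$$
is injective, because $\alpha$ is nonzero on the generic fiber of $Y\arrow S$.
By Serre duality, there is a class $\xi\in H^{d+1}(Y,\OO_Y)$ such that
\begin{equation}
\label{xi}
\int_Y\theta\wedge\alpha\wedge\xi=\int_S\theta\wedge e
\qquad\text{for all }\theta\in H^0(S,K_S\otimes L).
\end{equation}
Since $\sigma^*\alpha=\alpha$ and $\sigma^*e=-e$, the class $-\sigma^*\xi$ also
satisfies (\ref{xi}). By averaging, we can assume that $\sigma^*\xi=-\xi$. We
fix this class $\xi$.

For any $S'$ as above and any subvariety $Z\subset\A'\times Y$ of dimension
$d+1$, with resolution $\widetilde{Z}$, define $\Phi(Z)\in H^d(S',L^{-1})$ by
$$\int_{S'}\theta\wedge\Phi(Z)=\int_{\widetilde{Z}}\theta\wedge\alpha\wedge\xi
\qquad\text{for all }\theta\in H^0(S',K_{S'}\otimes L).$$
On the right, $\theta\wedge\alpha$ is pulled back from $\A'$ and $\xi$ from
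$Y$. Extend $\Phi$ linearly to cycles. It depends only on the class of a cycle
in $H^*(\A'\times Y,\Q)$.

Moreover, $\Phi$ vanishes on any cycle whose cohomology class restricts to zero
over some dense open subset of $S'$. Indeed, such a class is a sum of Gysin
images of classes on smooth projective varieties that do not dominate $S'$
\cite[Corollaire 8.2.8]{Deligne}. The form $\theta\wedge\alpha$ pulls back to
zero on those varieties, since $\theta$ does. By taking closures, we therefore
get a homomorphism
$$\Phi\colon CH_1\big((\A'\times Y)_{\C(S')}\big)\arrow H^d(S',L^{-1})$$
on the Chow group of the generic fiber over $S'$. It kills every class that has
a cohomologically trivial spread over an open subset of $S'$.

Suppose that $\C(S')$ contains a field of definition of the cycle $\delta'$.
Let $Y'$ be a resolution of the component of $Y\times_S S'$ that dominates
$S'$. The closure of each component of $\delta'$ maps rationally to $Y'$, and
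$\xi$ is pulled back from $Y'$. A component that does not dominate $Y'$
contributes zero to $\Phi$, because its image in $Y$ has dimension at most $d$.
For a generically finite morphism, the trace of top-degree forms is Serre dual
to pullback on top coherent cohomology. So (\ref{trace}) and (\ref{xi}) give
\begin{align*}
\int_{S'}\theta\wedge\Phi(\delta')
&=N\int_{Y'}\theta\wedge\alpha\wedge\xi
=N\int_Y(\operatorname{Tr}_g\theta)\wedge\alpha\wedge\xi\\
&=N\int_S(\operatorname{Tr}_g\theta)\wedge e
=N\int_{S'}\theta\wedge e.
\end{align*}
That is, $\Phi(\delta')=Ne$. Since $\sigma^*\xi=-\xi$, we have
$\Phi(\sigma_*\delta')=-Ne$, and hence
\begin{equation}
\label{value}
\Phi(z')=2Ne\in H^d(S',L^{-1}).
\end{equation}

We now pass to mixed characteristic. Choose a finitely generated subfield
$k_0\subset\C$ over which $S$, $\A$, $Y$, $f$, $\alpha$ and $\xi$ are defined,
identifying $L$ with $f^*\OO(d+1)$. Choose a discrete valuation ring $R_0$ with
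fraction field $k_0$ and residue characteristic $l$. By taking closures, we get
projective $R_0$-schemes $\fS$, $\fA$, $\fY$ which are models of $S$, $\A$,
$Y$, together with morphisms $\fA\arrow\fS\arrow\P^d_{R_0}$ extending the given
ones. These models may be singular. We write $L$ for the pullback of $\OO(d+1)$
to $\fS$. By flat base change, there is an integer $c\geq 0$ such that
$l^c\alpha$ and $l^c\xi$ come from elements
$$\alpha_0\in H^0(\fA,\Omega^1_{\fA/\fS}\otimes L^{-1}),\qquad
\xi_0\in H^{d+1}(\fY,\OO_{\fY}).$$
The integers $N$ and $c$ are now fixed.

Suppose that $z'=l^aw+y$ in $CH_1(\A_s\times Y_{\KK})$, with $y$ in $F^{d+1}$.
We will show that $l^a$ divides $2Nl^{2c}$, which proves the lemma.

Write $w=\sum_j n_jW_j$ with integral curves $W_j$ over $\KK$. Choose $S'$ with
$\C(S')\subset\KK$ large enough that $\delta'$, $y$ and the curves $W_j$ are
defined over $\C(S')$ and the relation $z'=l^aw+y$ holds there. By Lemma
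\ref{spread}, we can also arrange that $y$ has a cohomologically trivial spread
over an open subset of $S'$. These properties pass to any smooth projective
variety $T$ with a generically finite surjection to $S'$. So (\ref{value})
gives, for every such $T$,
\begin{equation}
\label{divide}
2Ne=l^a\Phi(w)\in H^d(T,L^{-1}).
\end{equation}

Let $k\subset\C$ be a finitely generated extension of $k_0$ such that
$S'\arrow S$ is defined over $k$ and the curves $W_j$ are defined over $k(S')$.
Let $R$ be a discrete valuation ring of $k$ dominating $R_0$. Let $\fS'$ be an
integral projective model of $S'$ over $R$ with a morphism to $\fS$.

The normalization of $W_j$ is a stable map to the generic fiber of the
projective $\fS'$-scheme $(\fA\times_{R_0}\fY)\times_{\fS}\fS'$. Stable maps of
fixed genus and degree to a projective scheme over a noetherian base form a
proper Artin stack over that base \cite[section 2]{AO}. Such a stack receives a
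proper surjection from a projective scheme over the base
\cite[Theorem 1.1]{Olsson}. So there is an integral scheme $\fT$, projective,
surjective and generically finite over $\fS'$, over which the normalization of
each $W_j$ extends to a flat proper family of nodal curves
$\pi_j\colon\fW_j\arrow\fT$, with a morphism
$$\fW_j\arrow\fA\times_{R_0}\fY$$
over $\fS$. After a blow-up, we can assume that $\fT_k$ is smooth. Equation
(\ref{divide}) holds on each connected component $T$ of $\fT_{\C}$, and so it
holds in
$$H^d(\fT_{\C},L^{-1})=H^d(\fT,L^{-1})\otimes_R\C.$$

Pull back $\alpha_0$ and $\xi_0$ to $\fW_j$. Apply the natural map from
$\Omega^1_{\fW_j/\fT}$ to the relative dualizing sheaf $\omega_j$, and then the
trace $R\pi_{j*}\omega_j[1]\arrow\OO_{\fT}$. This sends the product of
$\alpha_0$ and $\xi_0$ along
$$H^{d+1}(\fW_j,\Omega^1_{\fW_j/\fT}\otimes L^{-1})\arrow
H^{d+1}(\fW_j,\omega_j\otimes L^{-1})\arrow H^d(\fT,L^{-1})$$
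to a class $\varphi_j$. Over a component $T$ of $\fT_{\C}$, the total space of
$\fW_j$ is a Gorenstein variety which maps birationally onto the closure of
$W_j$. Its dualizing sheaf is $K_T\otimes\omega_j$, and its Serre duality trace
is the composition of the relative trace with the trace on $T$. It follows from
the definition of $\Phi$ that the image of $\varphi_j$ in
$H^d(\fT_{\C},L^{-1})$ is $\pm l^{2c}\Phi(W_j)$. Therefore $l^{2c}\Phi(w)$ is
the image of some class $\varphi\in H^d(\fT,L^{-1})$.

The morphism $\fT\arrow\P^d_R$ is proper and dominant, hence surjective. Let
$\rho$ be the map given by Lemma \ref{retract}, extended $\C$-linearly.
Multiplying (\ref{divide}) by $l^{2c}$ and applying $\rho$, we find that
$$2Nl^{2c}=l^a\rho(\varphi)\in l^aR.$$
Since $R$ has residue characteristic $l$, the integer $2Nl^{2c}$ is divisible
by $l^a$. This completes the proof of Lemma \ref{nondiv}.
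\end{proof}

\section{Hecke correspondences}

For an abelian group $G$, write $\widehat{G}=\varprojlim_a G/l^a$. If $G$ is
torsion-free, then so is $\widehat{G}$. If $G/l$ is finite, then $\widehat{G}$
is a finitely generated $\Z_l$-module.

\begin{theorem}
\label{main}
For each $d\geq 1$, there are a smooth complex projective variety $X$ of
dimension $d+2$ and classes $z_1,z_2,\ldots$ in $F^dCH_1(X)$ with the following
property. For every prime number $l$, the images of the $z_i$ in the $l$-adic
completion of $CH_1(X)/F^{d+1}$ are linearly independent over $\Z_l$. In
particular, $(\gr^d_FCH_1(X))/l$ is infinite for every prime number $l$.
\end{theorem}

\begin{proof}
Let $X$ be the variety over $\KK\cong\C$ from section \ref{ball}. Since $X$ is
defined over $K$, the group $\Gal(\KK/K)$ acts on $CH_1(X)$, preserving $F$.

As in Nori's argument for abelian 3-folds \cite{Nori89}, we tell apart the
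translates of a cycle by the places where their fields of definition ramify.
As in \cite[section 3]{Totaro}, it is enough to know that each cycle fails to
be divisible by some power of $l$.

\begin{lemma}
\label{inertia}
Let $K_1\subset\KK$ be a finite extension of $K$. Then there are a generic
point $s\in S(\KK)$, an isogeny $u\colon A_{\KK}\arrow\A_s^{\vee}$, and an
element $\tau\in\Gal(\KK/K_1)$ such that $\tau z(s,u)=-z(s,u)$.
\end{lemma}

\begin{proof}
The normalization of $B$ in $K_1$ is etale over the complement of some proper
closed subset $\Delta\subset B$. Choose a point $x\in\BB$ lying over the
divisor $D_1$. The group $SU(h)$ is dense in $SU(d,1)$, which acts transitively
on $\BB$. So there is an element $\gamma\in SU(h)$ such that $\gamma^{-1}x$
does not lie over $\Delta$. Let $p,q\colon B_{\gamma}\arrow B$ be its Hecke
correspondence. Let $H$ be the irreducible component of $q^{-1}(D_1)$ through
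the image of $\gamma^{-1}x$. Then $p(H)$ is not contained in $\Delta$.

View $\C(B_{\gamma})$ as an extension of $K$ by means of $p$, and embed it in
$\KK$ over $K$. Let $b\in B(\KK)$ be the composition of
$\Spec\KK\arrow B_{\gamma}$ with $q$, and let $s\in S(\KK)$ be a lift of $b$.
Then $s$ is generic. We can identify both $\A_s$ and $\A_{\sigma s}$ with the
fiber $(\A_B)_b$, and both $Y_s$ and $Y_{\sigma s}$ with $(Y_B)_b$. Let $u$ be
the isogeny $p^*\A_B\arrow q^*\A_B$ followed by the polarization. Then $u$ and
the line bundle $P$ are defined over $\C(B_{\gamma})$, and
$$z(s,u)=(1\times\iota_s)_*\delta-(1\times\iota_{\sigma s})_*\delta.$$
So it suffices to find an automorphism $\tau$ of $\KK$ that fixes $K_1$ and
$\C(B_{\gamma})$ and sends $s$ to $\sigma s$. Such an automorphism also sends
$\sigma s$ to $s$.

Let $O\subset\KK$ be a strict henselization of the local ring of $B_{\gamma}$
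at the generic point of $H$. Since $p$ maps $\Spec O$ into $B-\Delta$, the
field $K_1$ is contained in $\Frac O$. Since $q$ is etale and $S$ is smooth,
the finite flat $O$-scheme $S\times_{B,q}\Spec O$ is regular. It is therefore a
disjoint union of spectra of discrete valuation rings. Its closed points lie
over $D\subset S$, and so they are fixed by $\sigma$. Hence $\sigma$ preserves
each connected component. So $s$ and $\sigma s$ are two embeddings of the same
finite extension of $\Frac O$ into $\KK$. They are conjugate under
$\Gal(\KK/\Frac O)$, as we want.
\end{proof}

We construct the classes $z_i$ by induction. Given $z_1,\ldots,z_{i-1}$, choose
a finite extension $K_1$ of $K$ over which they are all defined. Lemma
\ref{inertia} gives a class $z_i=z(s,u)$ and an element $\tau_i\in\Gal(\KK/K)$
such that
$$\tau_iz_i=-z_i,\qquad \tau_iz_j=z_j\quad\text{for }j<i.$$
These choices do not depend on $l$. By Lemma \ref{deep}, each $z_i$ is in
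$F^dCH_1(X)$.

Fix a prime number $l$, and let $M$ be the $l$-adic completion of
$CH_1(X)/F^{d+1}$. This is a torsion-free $\Z_l$-module on which
$\Gal(\KK/K)$ acts linearly. By Lemma \ref{nondiv}, each $z_i$ has nonzero
image in $M$. Suppose that $c_1z_1+\cdots+c_iz_i=0$ in $M$, with $c_j\in\Z_l$.
Applying $1-\tau_i$ gives $2c_iz_i=0$, and so $c_i=0$. By descending induction,
all the $c_j$ are zero. Thus the $z_i$ are linearly independent in $M$.

The completion of $\gr^d_FCH_1(X)$ maps to $M$, and its image contains all the
$z_i$. So that completion is not finitely generated over $\Z_l$, and
$(\gr^d_FCH_1(X))/l$ is infinite.
\end{proof}

Write $X_d$ for the variety of Theorem \ref{main}.

\begin{proof}[Proof of Corollary \ref{range}]
For $1\leq\nu\leq n-2$, let $V_{\nu}=X_{\nu}\times\P^{n-\nu-2}$, and choose a
finite surjective morphism $V_{\nu}\arrow\P^n$. Let $X$ be a resolution of a
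component of the fiber product of all the $V_{\nu}$ over $\P^n$ that dominates
$\P^n$. Then $X$ is a smooth projective $n$-fold with a generically finite
surjection to each $V_{\nu}$.

Let $\nu<r<n$. The projective bundle formula, together with pullback and
pushforward along $X\arrow V_{\nu}$, gives correspondences
$$CH^{\nu+1}(X_{\nu})\arrow CH^r(X)\arrow CH^{\nu+1}(X_{\nu})$$
whose composition is multiplication by a positive integer. They preserve $F$.
So the images of the $z_i$ are linearly independent in the $l$-adic completion
of $\gr^{\nu}_FCH^r(X)$. Hence this group is infinite modulo $l$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{aj}]
Let $X=X_2\times\P^{n-4}$, and let $M$ be the $l$-adic completion of
$CH^3(X_2)/F^3$. For $3\leq r\leq n-1$, the projective bundle formula makes
$CH^3(X_2)$ a direct summand of $CH^r(X)$, compatibly with $F$. The resulting
homomorphism $CH^r(X)\arrow M$ kills the algebraically trivial cycles, since
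they form a divisible group and $M$ is $l$-adically separated. Since $M$ is
also torsion-free and complete, we get a $\Z_l$-linear map
$\widehat{G}\arrow M$. Each $z_i$ is in $F^2$, and so it has a nonzero multiple
which is homologically trivial with zero Abel--Jacobi invariant. Therefore the
image of $\widehat{G}$ in $M$ has infinite rank over $\Z_l$. So $G/l$ is
infinite.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AO} D.~Abramovich and F.~Oort. Stable maps and Hurwitz schemes in
mixed characteristics. {\it Contemp.\ Math.\ }{\bf 276} (2001), 89--100.

\bibitem{AC} A.~Albano and A.~Collino. On the Griffiths group of the cubic
sevenfold. {\it Math.\ Ann.\ }{\bf 299} (1994), 715--726.

\bibitem{Andre} Y.~Andr\'e. La conjecture du facteur direct.
{\it Publ.\ Math.\ IH\'ES }{\bf 127} (2018), 71--93.

\bibitem{Bhatt} B.~Bhatt. On the direct summand conjecture and its derived
variant. {\it Invent.\ Math.\ }{\bf 212} (2018), 297--317.

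\bibitem{BMPSTWW} B.~Bhatt, L.~Ma, Z.~Patakfalvi, K.~Schwede, K.~Tucker,
J.~Waldron, and J.~Witaszek. Globally $+$-regular varieties and the minimal
model program for threefolds in mixed characteristic.
{\it Publ.\ Math.\ IH\'ES }{\bf 138} (2023), 69--227.

\bibitem{BE} S.~Bloch and H.~Esnault. The coniveau filtration and
non-divisibility for algebraic cycles. {\it Math.\ Ann.\ }{\bf 304} (1996),
303--314.

\bibitem{BG} S.~Bloch and D.~Gieseker. The positivity of the Chern classes of
an ample vector bundle. {\it Invent.\ Math.\ }{\bf 12} (1971), 112--117.

\bibitem{CTS} J.-L.~Colliot-Th\'el\`ene and S.~Schreieder. Divisibility
phenomena in motivic Bloch--Ogus theory. arXiv:2605.22494.

\bibitem{Deligne} P.~Deligne. Th\'eorie de Hodge III.
{\it Publ.\ Math.\ IH\'ES }{\bf 44} (1974), 5--77.

\bibitem{Diaz} H.~A.~Diaz. Non-divisible cycles on products of very general
Abelian varieties. arXiv:1806.09195.

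\bibitem{Fakhruddin} N.~Fakhruddin. Algebraic cycles on generic Abelian
varieties. {\it Compositio Math.\ }{\bf 100} (1996), 101--119.

\bibitem{Jannsen94} U.~Jannsen. Motivic sheaves and filtrations on Chow groups.
{\it Motives}, Proc.\ Sympos.\ Pure Math.\ 55, Part 1, AMS (1994), 245--302.

\bibitem{Jannsen00} U.~Jannsen. Equivalence relations on algebraic cycles.
{\it The arithmetic and geometry of algebraic cycles}, Kluwer (2000), 225--260.

\bibitem{Mumford} D.~Mumford. Rational equivalence of 0-cycles on surfaces.
{\it J.\ Math.\ Kyoto Univ.\ }{\bf 9} (1969), 195--204.

\bibitem{Nori89} M.~Nori. Cycles on the generic abelian threefold.
{\it Proc.\ Indian Acad.\ Sci.\ Math.\ Sci.\ }{\bf 99} (1989), 191--196.

\bibitem{Nori93} M.~Nori. Algebraic cycles and Hodge theoretic connectivity.
{\it Invent.\ Math.\ }{\bf 111} (1993), 349--373.

\bibitem{Olsson} M.~Olsson. On proper coverings of Artin stacks.
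{\it Adv.\ Math.\ }{\bf 198} (2005), 93--106.

\bibitem{RS} A.~Rosenschon and V.~Srinivas. The Griffiths group of the generic
abelian 3-fold. {\it Cycles, motives and Shimura varieties}, Tata Institute of
Fundamental Research (2010), 449--467.

\bibitem{Saito} S.~Saito. Motives and filtrations on Chow groups.
{\it Invent.\ Math.\ }{\bf 125} (1996), 149--196.

\bibitem{Scavia} F.~Scavia. Varieties over $\overline{\Q}$ with infinite Chow
groups modulo almost all primes. {\it J.\ London Math.\ Soc.\ }{\bf 110}
(2024).

\bibitem{Schoen} C.~Schoen. Complex varieties for which the Chow group mod $n$
is not finite. {\it J.\ Algebraic Geom.\ }{\bf 11} (2002), 41--100.

\bibitem{Schreieder} S.~Schreieder. Infinite torsion in Griffiths groups.
{\it J.\ Eur.\ Math.\ Soc.\ }{\bf 27} (2025).

\bibitem{Shimura} G.~Shimura. On analytic families of polarized abelian
varieties and automorphic functions. {\it Ann.\ of Math.\ }{\bf 78} (1963),
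149--192.

\bibitem{SV} C.~Soul\'e and C.~Voisin. Torsion cohomology classes and algebraic
cycles on complex projective manifolds. {\it Adv.\ Math.\ }{\bf 198} (2005),
107--127.

\bibitem{Totaro} B.~Totaro. Complex varieties with infinite Chow groups modulo
2. {\it Ann.\ of Math.\ }{\bf 183} (2016), 363--375.

\bibitem{Voisin} C.~Voisin. Infinitesimal invariants for cycles modulo
algebraic equivalence and 1-cycles on Jacobians. arXiv:1304.4095.

\end{thebibliography}

\end{document}
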